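\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dil}{Dil}

\title{Polynomial-Ratio Hardness of {\sc Minimum $p$-Union} under Almost-ETH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\sc Minimum $p$-Union} asks for $p$ hyperedges of a given hypergraph that together cover as few vertices as possible. It is the hypergraph form of the minimization version of {\sc Densest $k$-Subgraph}. Problems in this family are believed to be hard to approximate within a polynomial factor, but such ratios have been derived only from average-case conjectures. Worst-case assumptions have given subpolynomial ratios, such as $2^{(\log N)^{1-\varepsilon}}$ under the Almost-Exponential Time Hypothesis (Almost-ETH).

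We obtain a polynomial ratio from the same hypothesis. For an absolute constant $c>0$, Almost-ETH rules out polynomial-time $N^c$-approximation of {\sc Minimum $p$-Union} on instances of size $N$. This holds even if every hyperedge has at most $\log^2N$ vertices, and even if the algorithm may return only $p/N^c$ hyperedges. Polynomial hardness follows for {\sc Small Set Bipartite Vertex Expansion} and {\sc Minimum Hypergraph Bisection}. The reduction uses no PCP theorem. It stores an assignment in a subspace, and controls that subspace with skew polynomials and the polynomial Freiman--Ruzsa theorem. Polynomial hardness of {\sc Densest $k$-Subgraph} on graphs remains open.
\end{abstract}

\section{Introduction}

An instance of {\sc Minimum $p$-Union} ({\sc M$p$U}) is a hypergraph and an integer $p$. The task is to choose $p$ hyperedges whose union is smallest. On graphs this is {\sc Smallest $p$-Edge Subgraph}, the minimization counterpart of {\sc Densest $k$-Subgraph} ({\sc D$k$S}). Fixing the number $k$ of vertices and maximizing the number of hyperedges they contain gives {\sc Densest $k$-Subhypergraph}. Throughout, the size $N$ of a hypergraph is its number of vertices plus its number of hyperedges.

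The known algorithms for these problems have polynomial ratios. Bhaskara et al.~\cite{BCCFV10} approximate {\sc D$k$S} within $O(N^{1/4+\varepsilon})$. For {\sc M$p$U}, Chlamt\'a\v{c} et al.~\cite{CDKKR18} achieved $O(\sqrt N)$, and Chlamt\'a\v{c}, Dinitz and Makarychev~\cite{CDM17} improved this to $O(N^{1/4+\varepsilon})$.

The evidence that polynomial ratios are necessary comes from random instances. The bound of~\cite{CDM17} is tight if a dense subhypergraph planted in a random hypergraph is hard to detect. Applebaum~\cite{App13} derived polynomial hardness of {\sc Densest $k$-Subhypergraph} from an assumption on random local functions. Random instances also give polynomial integrality gaps for strong relaxations of {\sc D$k$S}~\cite{BCVGZ12}.

Worst-case assumptions have given less. Khot~\cite{Kho06} excluded a PTAS for {\sc D$k$S} with a quasi-random PCP, which Hair and Sahai~\cite{HS26} recently adapted to a dense subhypergraph problem. Rashkovits~\cite{Ras26} obtained NP-hardness of some constant ratio from intermediate results in OpenAI's work on {\sc Sparsest Cut}. The result closest to ours is due to Manurangsi~\cite{Man26}. He introduced Almost-ETH and showed that it rules out the ratio $2^{(\log N)^{1-\varepsilon}}$ for {\sc D$k$S} and {\sc Smallest $p$-Edge Subgraph}, and hence for {\sc M$p$U}. He left polynomial ratios open, and suggested that reaching them might require proving the sliding scale conjecture~\cite{BGLR93}.

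\subsection{Our Results}

We reach a polynomial ratio for hypergraphs, under the hypothesis of~\cite{Man26}.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ for which the following holds. Assuming Almost-ETH, no polynomial-time algorithm, given integers $k,p$ and a hypergraph of size $N$ with hyperedges of at most $\log^2N$ vertices, can tell these two cases apart:
\begin{itemize}
\item Some set of at most $k$ vertices contains at least $p$ hyperedges.
\item Every set of at most $kN^c$ vertices contains fewer than $p/N^c$ hyperedges.
\end{itemize}
\end{theorem}

By the algorithm of~\cite{CDM17}, the ratio is optimal up to the value of $c$. Our $c$ is tiny, and we do not try to optimize it. The reduction is deterministic and takes time $2^{m^{17/18+o(1)}}$ on a formula with $m$ clauses. It therefore rules out running time $2^{(\log N)^{1.05}}$ as well.

{\bf Comparison to Previous Results.} To our knowledge, Theorem~\ref{thm:main} is the first polynomial-ratio hardness for {\sc M$p$U} from a worst-case assumption. It falls short of the question in~\cite{Man26} in one respect: our hyperedges have polylogarithmic size, and we prove nothing new for graphs.

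The method differs from earlier ones. The vertices in~\cite{Man26} are partial assignments, and the gap obtained there grows more slowly than any power of the instance size. For a polynomial gap we need an instance of size $2^{O(L)}$ and gap $2^{\Omega(L)}$ that encodes many more than $L$ bits of a witness. Our witness is a subspace of $\F_2^{O(L)}$, which has room for $\Theta(L^2)$ bits.

{\bf Implications of Our Results.} In {\sc Small Set Bipartite Vertex Expansion} one seeks $p$ left vertices of a bipartite graph with the fewest neighbors. In {\sc Minimum Hypergraph Bisection} one splits the vertices into two equal halves, cutting as few hyperedges as possible. Polynomial hardness of both was known under planted conjectures~\cite{CDM17,RSS18}.

\begin{corollary}\label{cor:main}
Assuming Almost-ETH, for some $c>0$ there is no polynomial-time $N^c$-approximation for {\sc M$p$U}, {\sc Small Set Bipartite Vertex Expansion} or {\sc Minimum Hypergraph Bisection}. The same holds for {\sc Densest $k$-Subhypergraph}, even if the algorithm may use $kN^c$ vertices.
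\end{corollary}

\section{Preliminaries and Notations}

Logarithms are in base two, and $[k]=\{0,\dots,k-1\}$. All fields have characteristic two, so we ignore signs. Constants hidden by $O(\cdot)$ are absolute unless we say otherwise.

\subsection{Almost-Exponential Time Hypothesis}

\begin{hypothesis}[Almost-ETH~\cite{Man26}]
There is no $\gamma>0$ such that 3SAT on $n$ variables is solvable in time $O(2^{n^{1-\gamma}})$.
\end{hypothesis}

The hypothesis implies the same bound with the number of clauses in place of $n$~\cite[Lemma~4]{Man26}, and this is the form we use. It is equivalent to the Satisfiability Hypothesis of Stearns and Hunt, and it is consistent with the recent refutations of ETH~\cite{MIT26}.

\subsection{Additive Combinatorics}

The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT25} states the following. If a nonempty $A\subseteq\F_2^t$ has $|A+A|\le\lambda|A|$, then $A$ is covered by at most $2\lambda^{12}$ cosets of a subspace of size at most $|A|$. We combine it with the Balog--Szemer\'edi--Gowers theorem, as in work on linearity testing~\cite{Sam07}.

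\begin{lemma}\label{lem:pfr}
Let $\lambda\ge2$, and let $A,B,S\subseteq\F_2^t$ have size at most $s$. Suppose $a+b\in S$ for at least $s^2/\lambda$ pairs $(a,b)\in A\times B$. Then some subspace of size at most $s$ has a coset containing at least $s/\lambda^{O(1)}$ elements of $A$.
\end{lemma}

\begin{proof}
The Balog--Szemer\'edi--Gowers theorem~\cite[Theorem~2.29]{TV06} gives $A'\subseteq A$ and $B'\subseteq B$, both of size at least $s/\lambda^{O(1)}$, with $|A'+B'|\le\lambda^{O(1)}s$. By Ruzsa's triangle inequality, $|A'+A'|\le|A'+B'|^2/|B'|\le\lambda^{O(1)}|A'|$. Apply the polynomial Freiman--Ruzsa theorem to $A'$.
\end{proof}

For subspaces $H,H'$, let $\dist(H,H')=\dim(H+H')-\dim(H\cap H')$. The next lemma is of a known type~\cite{Wag98,KP21}. Its bound does not depend on the size of the group.

\begin{lemma}\label{lem:fixed}
Let a finite group $\Gamma$ act linearly on a finite vector space. If $\dist(H,gH)\le\eta$ for all $g\in\Gamma$, then $\dist(H,H')\le\eta$ for some $\Gamma$-invariant subspace $H'$.
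\end{lemma}

\begin{proof}
Let $f(X)$ be the average of $\dist(X,gH)$ over $g\in\Gamma$. Since $\dist(X,Y)=2\dim(X+Y)-\dim X-\dim Y$, we have $f(X+X')+f(X\cap X')\le f(X)+f(X')$. So the minimizers of $f$ are closed under sums. The largest minimizer $H'$ is invariant, because $f$ is. Hence $\dist(H',H)=f(H')\le f(H)\le\eta$.
\end{proof}

\subsection{Skew Polynomials}\label{sec:skew}

{\bf Parameters.} Fix a 3SAT formula $\varphi$ with $m$ clauses, where $m$ is large. Let $d=16$ and $\nu=\lceil m^{1/18}\rceil$. Let $r_1,\dots,r_d$ be the $d$ smallest primes above $1+\log\nu$, and put $n_l=2^{r_l}-1$. The $n_l$ are odd and pairwise coprime, and $\nu\le n_l\le\nu^{1+o(1)}$ by the prime number theorem. Define
\[
n=\prod_l n_l,\qquad n_*=\max_l n_l,\qquad M=n/n_{16},\qquad r=\prod_l r_l,\qquad L=r\,n\,n_*=m^{17/18+o(1)}.
\]
Let $F$ be the field with $2^r$ elements. Its size exceeds every fixed power of $n$. Fix $\zeta_l\in F$ of order $n_l$ and a generator $\omega$ of $F^*$. The product $\zeta=\prod_l\zeta_l$ has order $n$, and $F=\F_2(\zeta)$.

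Fix also $\beta\in F$ such that $X^2+X+\beta$ is irreducible over $F$, and call its roots $\rho,\bar\rho$. The ratio $\rho/\bar\rho\ne1$ has norm one over $F$. The only element of $F$ with norm one is $1$, so $\rho/\bar\rho\notin F$.

{\bf Rings.} Let $K=F(x_1,\dots,x_d)$, and let $\sigma$ be the substitution $x_l\mapsto\zeta_lx_l$, applied to all $l$ at once. It has order $n$ and fixed field $K_0=F(x_1^{n_1},\dots,x_d^{n_d})$. Let $z$ be another variable, fixed by $\sigma$. We work in the skew polynomial ring~\cite{Ore33}
\[
\cR=F[x_1,\dots,x_d,z][\tau],\qquad \tau f=\sigma(f)\,\tau .
\]
It acts on $K(z)$, with $\tau$ acting as $\sigma$. An element of $\cR$ is \emph{small} if its degree is $O(n_l)$ in each $x_l$, $O(n_*)$ in $z$ and $O(M)$ in $\tau$.

Let $\cE$ be the division ring of fractions of $\cR$, and let $\cD\subseteq\cE$ be the division ring generated by $K$ and $\tau$. Elements of $\cD$ expand as Laurent series $\sum_{e\ge e_0}\tau^ea_e$ with $a_e\in K$. The field $Z=K_0(\tau^n)$ is central in $\cD$, we have $\dim_Z\cD=n^2$, and $\cE=\cD\otimes_ZZ(z)$. An element of $\cE$ is thus a vector of $n^2$ rational functions of $z$. Its \emph{poles} are the finite poles of these functions in the algebraic closure of $Z$.

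{\bf Automorphisms.} Each of the following automorphisms of $\cE$ fixes $F$ and all variables not shown:
\[
\Omega_l:x_l\mapsto\zeta_lx_l,\qquad \Lambda_l:\tau\mapsto\zeta_l\tau,\qquad \alpha_0:z\mapsto\omega z,\qquad \alpha_1:z+1\mapsto\omega(z+1).
\]
Note that $\Lambda_l(y)=x_l^{-1}yx_l$. Let $\cG=\{\Omega_l^{\pm1},\Lambda_l^{\pm1}:1\le l\le d\}$, and write $n_g$ for the order of $g\in\cG$. The elements of $\cG$ commute and fix $Z(z)$. The map $E_l=\sum_{j\in[n_l]}\Lambda_l^j$ keeps exactly those terms of a series whose exponent is divisible by $n_l$.

Let $R_a$ be the space of polynomials in $F[x_1,\dots,x_d,z]$ of degree less than $an_l$ in each $x_l$ and less than $an_*$ in $z$. It has dimension $a^{d+1}nn_*$. We record three standard facts.

\begin{fact}\label{fact:ker}
The kernel in $R_a$ of a nonzero $Q\in K(z)[\tau]$ of $\tau$-degree at most $e$ has $F$-dimension at most $e\,a^{d+1}n_*$.
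\end{fact}

Indeed, the kernel in $K(z)$ has dimension at most $e$ over the fixed field $K_0(z)$. So its elements are determined by at most $e$ of their coordinates in the monomial basis of $K(z)$ over $K_0(z)$. On $R_a$, each coordinate ranges over an $F$-space of dimension $a^{d+1}n_*$.

\begin{fact}\label{fact:val}
The lexicographic degree on $\cR$ extends to a valuation on $\cE$ with residue field $F$. The automorphisms above preserve degrees and residues. Every element of $\cE$ that is algebraic over $F$ lies in $F$.
\end{fact}

For the last claim, such an element $y$ generates a finite field, all of whose nonzero elements have degree zero. Hence $y$ equals its residue.

\begin{fact}\label{fact:cramer}
If $y\ne0$ and $y'$ lie in $\cD[z]$ and have $z$-degree at most $e$, then $y^{-1}y'$ and $y'y^{-1}$ can each be written with a numerator in $\cD[z]$ and a denominator in $Z[z]$, both of degree at most $n^2e$.
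\end{fact}

This is Cramer's rule for left and right multiplication by $y$.

Finally, two vectors over $\cE$ are \emph{parallel}, written $y\parallel y'$, if one is a right scalar multiple of the other. The zero vector is parallel to every vector. Two vectors are parallel exactly when their restrictions to every pair of coordinates are.

\section{The Reduction and Proof of the Main Theorem}

The reduction passes through a problem about subspaces. A \emph{subspace instance} consists of an integer $u$, spaces $\cV_1,\dots,\cV_J$ and $\cU_1,\dots,\cU_C$ over $\F_2$, groups $\Gamma_c\le GL(\cU_c)$, and linear maps $\phi_e:\cV_{j(e)}\to\cU_{c(e)}$ for $e$ in an index set $E$. Given subspaces $H_c\subseteq\cU_c$, put
\[
W_j=\{v\in\cV_j:\ \phi_e(v)\in H_{c(e)}\text{ whenever }j(e)=j\}.
\]
The instance is \emph{$\eta$-feasible} if there are $\Gamma_c$-invariant subspaces $H_c$ with $|\dim H_c-u|\le\eta$ for all $c$ and $\dim W_j\ge u-\eta$ for all $j$.

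From a subspace instance we build the following hypergraph, and we set $p=2^{(J+2C)u}$.
\begin{itemize}
\item The vertex set is the disjoint union of one copy of each $\cV_j$ and three copies of each $\cU_c$.
\item There is one hyperedge for every choice of $X_j\in\cV_j$ and $Y_c,Y_c'\in\cU_c$, for all $j$ and $c$. It contains each $X_j$, each $Y_c$ in the first copy of $\cU_c$, and each $Y_c'$ in the second copy. In the third copy it contains $Y_c+gY_c'$ for all $g\in\Gamma_c$, and $Y_c+\phi_e(X_{j(e)})$ for all $e$ with $c(e)=c$.
\end{itemize}

\begin{lemma}\label{lem:hyper}
If the instance is $0$-feasible, then some $(J+3C)2^u$ vertices contain at least $p$ hyperedges. If $\eta\ge1$ and at most $2^{u+\eta}$ vertices contain at least $2^{-\eta}p$ hyperedges, then the instance is $O(\eta)$-feasible. The hidden constant depends only on $J$, $C$ and $|E|$.
\end{lemma}

Most of our work goes into showing that subspace instances are hard, with a gap linear in their dimension.

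\begin{theorem}\label{thm:sub}
There is a constant $\delta_0>0$ such that, in time $2^{O(L)}$, one can compute from $\varphi$ a subspace instance with the following properties. We have $J,C,|E|=O(1)$, $u=\Theta(L)$ and $|\Gamma_c|\le n^2$, and all spaces have dimension $O(L)$. If $\varphi$ is satisfiable, the instance is $0$-feasible. Otherwise it is not $\delta_0L$-feasible.
\end{theorem}

Each intended $W_j$ is essentially the image of a vector of skew polynomials, whose coefficients store the assignment. As in Gabidulin codes~\cite{Gab85}, a nonzero skew polynomial of low degree has a small kernel. This turns approximate relations between subspaces into exact identities over $\cE$.

The main obstacle is that nothing forces a subspace to be the graph of a function. In a CSP each variable receives one label, whereas here a cheater may take all labels at one location. Such a choice amounts to setting an unknown to $\infty$, and this satisfies most equations vacuously. We therefore need a system of equations over $\cE$ that has no solutions at infinity. We build it through two intermediate problems.

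A \emph{program} is a straight-line computation over $\cD$ with one input $U$ and $O(1)$ gates and tests. A gate applies one of the maps $\Omega_l,\Lambda_l,E_l$ to an earlier value, or forms a left linear combination of earlier values with small coefficients from $\cR\cap\cD$. A test has the form $Y=0$ or $(Y_1,Y_2)\parallel(Y_3,Y_4)$. The program \emph{accepts} $U$ if all tests hold.

A \emph{line system} has $O(1)$ unknown \emph{nonzero} vectors $v_j$ over $\cE$, each of length $O(1)$. It has $O(1)$ constraints
\[
g(Av_j)\parallel Bv_{j'},\qquad g\in\cG\cup\{\mathrm{id},\alpha_0,\alpha_1\},
\]
where $A$ and $B$ are matrices with $O(1)$ small entries. A solution is \emph{small} if its entries are small. It is \emph{bounded} if its entries lie in $\cD[z]$ and have $z$-degree at most $n^3$.

All three constructions below take time $2^{O(L)}$.

\begin{lemma}\label{lem:prog}
From $\varphi$ one can construct a program with two properties. If $\varphi$ is satisfiable, it accepts a small nonzero $U\in\cR\cap\cD$. If it accepts any nonzero $U\in\cD$, then $\varphi$ is satisfiable.
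\end{lemma}

\begin{lemma}\label{lem:lines}
From a program one can construct a line system with two properties. If the program accepts a small nonzero $U\in\cR\cap\cD$, the system has a small solution. If the system has a bounded solution, the program accepts some nonzero $U\in\cD$.
\end{lemma}

\begin{lemma}\label{lem:transfer}
From a line system one can construct a subspace instance with the size parameters of Theorem~\ref{thm:sub} and two properties. If the system has a small solution, the instance is $0$-feasible. If the instance is $\delta_0L$-feasible, the system has a bounded solution.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Apply Lemmas~\ref{lem:prog}, \ref{lem:lines} and~\ref{lem:transfer} in this order.
\end{proof}

We prove the four lemmas starting from the hypergraph and working back to the formula.

\subsection{Proof of Lemma~\ref{lem:hyper}}

For the first claim, choose a $u$-dimensional subspace of each $W_j$. Let $X_j$ range over it, and let $Y_c,Y_c'$ range over $H_c$. This gives $p$ hyperedges, which use at most $2^u$ vertices from each copy.

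For the second claim, write $s\gtrsim t$ for $s\ge2^{-O(\eta)}t$. Let $\cP$ be the family of tuples $(X_j,Y_c,Y_c')_{j,c}$ whose hyperedges lie in the given vertex set. Let $S_c$ be the part of that set in the third copy of $\cU_c$. Each of the $J+2C$ coordinates takes at most $2^{u+\eta}$ values on $\cP$. Consequently:
\begin{quote}
$(*)$ A subfamily of $\cP$ of size $\gtrsim p$ has $\gtrsim2^{iu}$ distinct projections onto any $i$ coordinates.
\end{quote}
We shrink $\cP$ a bounded number of times, always keeping $|\cP|\gtrsim p$.

{\bf Finding subspaces.} Treat $c=1,\dots,C$ in turn. Discard the tuples whose value of $Y_c$ occurs fewer than $|\cP|/2^{u+\eta+1}$ times. At least half of the tuples remain. By $(*)$ they contain $\gtrsim2^{2u}$ pairs $(Y_c,Y_c')$, and each pair has its sum in $S_c$. Lemma~\ref{lem:pfr} gives a subspace $H_c$ with $|H_c|\le2^{u+\eta}$ and a coset $y_c+H_c$ containing $\gtrsim2^u$ of the remaining values of $Y_c$. Keep only the tuples with $Y_c$ in this coset. Each remaining value was frequent, so still $|\cP|\gtrsim p$. Note that $|\dim H_c-u|=O(\eta)$.

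{\bf Bounding the number of cosets.} Call a tuple \emph{heavy} if, for every $c$, at least $\vartheta2^u$ tuples of $\cP$ agree with it outside the coordinate $Y_c$. At most $C\vartheta2^u\cdot2^{(J+2C-1)(u+\eta)}$ tuples are not heavy. So for a suitable $\vartheta\gtrsim1$, at least half of the tuples are heavy.

Take a heavy tuple. Let $t$ be one of its vectors $gY_c'$ with $g\in\Gamma_c$, or $\phi_e(X_{j(e)})$ with $c(e)=c$. Varying $Y_c$ shows that $S_c$ has at least $\vartheta2^u$ elements in the coset $y_c+t+H_c$. Hence all such $t$, over all heavy tuples and all $g$, lie in at most $2^\eta/\vartheta$ cosets of $H_c$.

{\bf Conclusion.} By pigeonhole we pass to $\gtrsim p$ heavy tuples on which every $\phi_e(X_{j(e)})$ is constant modulo $H_{c(e)}$ and every $Y_c'$ is constant modulo $H_c$. By $(*)$, $X_j$ takes $\gtrsim2^u$ values. Their differences lie in $W_j$, so $\dim W_j\ge u-O(\eta)$.

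Likewise $Y_c'$ takes $\gtrsim2^u$ values. For any fixed $g\in\Gamma_c$, the vector $gY_c'$ is constant modulo $H_c$ on $\gtrsim2^u$ of them. Their differences lie in $H_c\cap g^{-1}H_c$. Thus $\dist(H_c,gH_c)=O(\eta)$ for every $g$. By Lemma~\ref{lem:fixed}, we may replace each $H_c$ by an invariant subspace at distance $O(\eta)$. This lowers each $\dim W_j$ by $O(|E|\eta)$ at most. \qed

\subsection{Proof of Lemma~\ref{lem:transfer}}

The idea is to require that $W_j$ have low-dimensional projections onto windows along the orbits of $\sigma$. Interpolation then yields an operator that annihilates $W_j$, as in the list decoding of folded Reed--Solomon codes~\cite{GR08,GW13,GK16}.

{\bf Normal form.} The constraint $\Lambda_l(y)\parallel y'$ is equivalent to $y\parallel x_ly'$, and $\Lambda_l^{-1}(y)\parallel y'$ is equivalent to $x_ly\parallel y'$. So we may assume that each $g$ is a substitution in $x_1,\dots,x_d,z$. Then $g(Qf)=g(Q)g(f)$ for an operator $Q$ and a polynomial $f$. We may also assume that all matrices have two rows. For each pair of coordinates of each unknown, we add the trivial constraint that this pair is parallel to itself. Let $m_j$ be the length of $v_j$.

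Choose a constant integer $a$ so large that the following hold for all small solutions and all constraints.
\begin{itemize}
\item We have $v_jR_1\subseteq R_a^{m_j}$, and the matrices map vectors over $R_a$ into $R_{2a}^2$.
\item The entries of $A$, $B$, $v_j$, $Av_j$ and $Bv_{j'}$ have $\tau$-degree at most $\Delta=aM$.
\end{itemize}
Note that $\Delta=o(n)$. Next choose a constant integer $t>2a$ with $8(t-2a)^{d+1}>7t^{d+1}$. Finally let $h=\lfloor\delta n\rfloor$, where $\delta>0$ is a sufficiently small constant.

{\bf The instance.} For each $l$, fix $t$ elements of $F^*$ in distinct cosets of $\langle\zeta_l\rangle$, and let $\Xi\subseteq F^d$ be the product of these sets. The $\sigma$-orbits of the points of $\Xi$ fill a grid with $tn_l$ points on axis $l$. Fix also $tn_*$ values of $z$ in $F$.

A \emph{window} is a triple $(\xi,z_0,i)$, where $\xi\in\Xi$, $z_0$ is one of the fixed values, and $0\le i<\lceil n/h\rceil$. There are $b=t^{d+1}n_*\lceil n/h\rceil=O(n_*)$ windows. The \emph{view} of a pair of polynomials $y=(y_1,y_2)$ through this window is
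\[
\big((\tau^ey_k)(\xi,z_0)\big)_{k\in\{1,2\},\ ih\le e<(i+5)h}\in F^{10h}.
\]
For each constraint $c$, let $\cU_c=(F^{10h})^b$, with one block for each window. Let $\Gamma_c$ be generated by two maps: multiplication by $\zeta$, and multiplication of the $i$-th block by $\zeta^i$ for all $i\in[b]$. Then $|\Gamma_c|\le n^2$. Since $F=\F_2(\zeta)$ and $b\le n$, the $\Gamma_c$-invariant subspaces are exactly the direct sums of $F$-subspaces of the blocks.

Let $u=rb(5h+\Delta)$, so that $5L\le u=O(L)$, and let $s=\lceil u/(0.9L)\rceil$. The space $\cV_j$ is the direct sum of $s$ copies of $R_a^{m_j}$. A constraint $c$ of the form $g(Av_j)\parallel Bv_{j'}$ contributes $2s$ maps into $\cU_c$. They send each copy $w$ in $\cV_j$ to the views of $g(Aw)$, and each copy $w'$ in $\cV_{j'}$ to the views of $Bw'$. For any choice of the $H_c$, the space $W_j$ is then a direct sum of $s$ copies of one subspace $W_j^0\subseteq R_a^{m_j}$.

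{\bf Completeness.} Take a small solution. For a constraint $c$, the vectors $y=g(Av_j)$ and $y'=Bv_{j'}$ in $\cR^2$ are parallel and have $\tau$-degree at most $\Delta$. Some nonzero row $Q\in K(z)[\tau]^2$ of degree at most $\Delta$ satisfies $Qy=Qy'=0$. Indeed, annihilating one nonzero vector imposes $2\Delta+1$ linear conditions on $2\Delta+2$ unknowns over $K(z)$, and the other vector is a right multiple of it.

The view of $yf+y'f'$ through $(\xi,z_0,i)$ is obtained from values of $f$ and $f'$ by a matrix with $10h$ rows. These rows list the coefficients of the operators $\tau^e(y_k,y'_k)$, evaluated at $(\xi,z_0)$. Before evaluation, the rows satisfy $5h-\Delta$ independent relations over $K(z)$, namely $\tau^eQ$ for $ih\le e<(i+5)h-\Delta$. Evaluation cannot increase the rank. So all these views lie in an $F$-space of dimension $5h+\Delta$.

Let $H_c$ be the direct sum of these spaces. It is invariant and has dimension $u$ over $\F_2$. Moreover $W_j^0\supseteq v_jR_1$. By Fact~\ref{fact:ker}, the latter space has dimension at least $r(n-\Delta)n_*\ge0.9L$ over $\F_2$. Hence $\dim W_j\ge u$.

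{\bf Soundness.} Suppose the instance is $\delta_0L$-feasible, where $\delta_0$ is small. Then each $H_c$ has $F$-dimension at most $6hb$, and each $W_j^0$ is an $F$-space of dimension at least $nn_*/2$.

We first find, for each constraint $c$, a nonzero row $Q=(Q_1,Q_2)$ that annihilates both $g(AW_j^0)$ and $BW_{j'}^0$. We seek it with $\tau$-degree less than $4h$ and coefficients in $R_{t-2a}$. This gives $8h(t-2a)^{d+1}nn_*$ unknowns over $F$.

For a window $(\xi,z_0,i)$ and $ih\le e<(i+1)h$, the value $(\tau^eQy)(\xi,z_0)$ is a linear function of the view of $y$. We require this function to vanish on the corresponding block of $H_c$. In total this imposes at most
\[
h\cdot6hb\le6ht^{d+1}n_*(n+h)\le7ht^{d+1}nn_*
\]
linear conditions, so a nonzero $Q$ exists. For $y$ in either of the two spaces, $Qy$ lies in $R_t$ and vanishes on the whole grid. Hence $Qy=0$.

Now fix $j$. The projection of $W_j^0$ onto some coordinate, say the first, has dimension at least $nn_*/(2m_j)$. If $\delta$ is small enough, Fact~\ref{fact:ker} gives:
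\begin{quote}
$(**)$ No nonzero operator of $\tau$-degree at most $4h(m_j+2)+\Delta$ annihilates this projection.
\end{quote}
The trivial constraints give, for each $i>1$, operators with $Q_iw_i=Q_i'w_1$ for all $w\in W_j^0$. They have degree less than $4h$ and are not both zero, so $Q_i\ne0$ by $(**)$. Put $Q_1=Q_1'=1$, and define $v_j=(Q_i^{-1}Q_i')_i\ne0$.

We claim that every row $\ell=(\ell_i)_i$ over $\cR$ of $\tau$-degree at most $4h+\Delta$ that annihilates $W_j^0$ satisfies $\ell v_j=0$. There is a nonzero $P\in K(z)[\tau]$ of degree at most $4hm_j$ such that each $P\ell_i$ has the form $S_iQ_i$ with $S_i\in K(z)[\tau]$. This is because a zero remainder on division by $Q_i$ amounts to fewer than $4h$ linear conditions on $P$. For $w\in W_j^0$ we get
\[
0=P\ell w=\Big(\sum_iS_iQ_i'\Big)w_1 .
\]
The operator in parentheses equals $P\ell v_j$ and has degree at most $4h(m_j+2)+\Delta$. By $(**)$ it is zero, which proves the claim.

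For a constraint $c$ with annihilator $Q$, apply the claim to the rows $g^{-1}(Q)A$ and $QB$. It shows that $g(Av_j)$ and $Bv_{j'}$ both lie in the kernel of the nonzero row $Q$ in $\cE^2$. So they are parallel.

Finally, the $Q_i$ and $Q_i'$ have $z$-degree $O(n_*)$. By Fact~\ref{fact:cramer}, multiplying $v_j$ by a suitable nonzero element of $Z[z]$ puts its entries in $\cD[z]$, with degree $O(n^2n_*)\le n^3$. Right scaling preserves all constraints, so the solution is bounded. \qed

\subsection{Proof of Lemma~\ref{lem:lines}}

We need two tools. The first excludes infinite values. The second is Abramov's dispersion argument from rational summation~\cite{Abr75}, and it will let us detect a single pole.

\begin{lemma}\label{lem:irred}
Let either $g\in\cG$ and $\kappa=z$, or $g\in\{\alpha_0,\alpha_1\}$ and $\kappa=1$. If $H,H'\in\cE$ satisfy $g(H,H')\parallel(H',\kappa H'+\beta\kappa^2H)$, then $H=H'=0$.
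\end{lemma}

\begin{proof}
If exactly one of $H,H'$ is zero, the two vectors are not parallel. If neither is zero, then $y=H'H^{-1}/\kappa$ satisfies $g(y)y+y+\beta=0$. By Fact~\ref{fact:val}, $y$ has degree zero, and its residue is a root of $X^2+X+\beta$ in $F$. There is no such root.
\end{proof}

\begin{lemma}\label{lem:poles}
Let $i\in\{0,1\}$, let $G\in\cE$ have at most $n^6$ poles, and let $G_0=\alpha_i^2G+\alpha_iG+\beta G$. If $G_0$ has a pole other than $i$, then it has two distinct poles $z',z''$ with $z''+i=\omega^j(z'+i)$, where $1\le j\le2n^6$.
\end{lemma}

\begin{proof}
The function $G$ must have a pole $z_0\ne i$. Label the point $i+\omega^e(z_0+i)$ by $e$, modulo $|F|-1$. Take a maximal run $e_1<\dots<e_k$ of poles of $G$ whose consecutive gaps are at most $2$. The run does not wrap around, since $|F|$ is much larger than $n^6$. Of the three terms of $G_0$, only $\beta G$ has a pole at $e_k$, and only $\alpha_i^2G$ has a pole at $e_1-2$. So $G_0$ has poles at both points.
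\end{proof}

A \emph{register} is a pair $(w_0,w)$ of linear forms in one unknown vector. In a given solution, it \emph{holds} $y\in\cE$ if $w_0\ne0$ and $y=ww_0^{-1}$. We use two observations repeatedly.
\begin{itemize}
\item If a register holds $y$ and $(w_0',w')$ is parallel to it, then $w'=yw_0'$. In particular, $w_0'=0$ forces $w'=0$.
\item In a bounded solution, a ratio of two linear forms in the same unknown has numerator and denominator of degree at most $n^6$, by Fact~\ref{fact:cramer}. So it has at most $n^6$ poles. If it is also fixed by $\alpha_0$, then it lies in $\cD$, because $\omega$ has order larger than $n^6$.
\end{itemize}
We may impose a linear equation $\ell(v)=0$ on an unknown $v$, by requiring $(\ell(v),0)\parallel(0,v_i)$ for every coordinate $i$. An unknown $v$ of length one gives a register $(v,v)$ that holds $1$.

Registers will represent values of the program divided on the right by the input $U$. To describe how the automorphisms act on such ratios, we introduce an unknown $(a_g,b_g)$ for each $g\in\cG$, with the constraints
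\begin{equation}\label{eq:cocycle}
\alpha_0(a_g,b_g)\parallel(a_g,b_g),\qquad g^{-1}(b_g,a_g)\parallel(a_{g^{-1}},b_{g^{-1}}).
\end{equation}
Its intended value is $(U,gU)$. Whenever $a_g\ne0$, the element $c_g=b_ga_g^{-1}$ lies in $\cD$, and we define the $Z(z)$-linear map
\[
T_g(y)=g(y)\,c_g .
\]
We also put $q_\lambda=\lambda^2+\lambda z+\beta z^2=(\lambda+\rho z)(\lambda+\bar\rho z)$, and $D_g=\prod_\lambda q_\lambda$, where $\lambda$ runs over the $n_g$-th roots of unity.

{\bf Gadgets.} Each gadget introduces one new unknown vector. Below we analyze it in a bounded solution, assuming that its input registers hold values and that $a_g\ne0$. In each case we show that the first coordinate $w_0$ is nonzero, and we then scale it to $1$. The first two gadgets are classical constructions of projective geometry, due to von Staudt.

\begin{enumerate}
\item \emph{Combination.} The unknown is $(w_0,w_1,\dots,w_k)$, and $(w_0,w_i)$ must be parallel to the $i$-th input register, which holds $y_i$. If $w_0=0$, the whole vector vanishes. So $w_i=y_i$, and the register $(w_0,\sum_i\kappa_iw_i)$ holds $\sum_i\kappa_iy_i$. Zero tests and parallelism tests on the $y_i$ are imposed on the $w_i$.

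\item \emph{Twist.} Given a register $(v_0,v)$ holding $y$, the unknown is $(w_0,w_g,w)$, with
\[
(w_0,w_g)\parallel(a_g,b_g),\qquad g(v_0,v)\parallel(w_g,w).
\]
Then $w_g=c_gw_0$ and $w=g(y)w_g$. So $w_0\ne0$, and $(w_0,w)$ holds $T_g(y)$.

\item \emph{Resolvent.} Given a register holding $y$, the unknown is $(w_0,w_g,w,H,H')$. We require that $(w_0,w)$ be parallel to the input, that $(w_0,w_g)\parallel(a_g,b_g)$, and that
\[
g(w_0,H,H')\parallel(w_g,\ H',\ w+zH'+\beta z^2H).
\]
If $w_0=0$, then $w_g=w=0$, and Lemma~\ref{lem:irred} gives $H=H'=0$. So we may take $w_0=1$. The right side is then the left side multiplied by $c_g$. Thus $(w_0,H)$ holds the unique solution $H$ of
\begin{equation}\label{eq:res}
(T_g^2+zT_g+\beta z^2)H=y .
\end{equation}

\item \emph{Pole test at $i\in\{0,1\}$.} Given a register holding $y$, the unknown is $(w_0,w,G,G')$. We require that $(w_0,w)$ be parallel to the input, and that
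\[
\alpha_i(w_0,G,G')\parallel(w_0,\ G',\ w+G'+\beta G).
\]
Again $w_0\ne0$ by Lemma~\ref{lem:irred}. So $y=\alpha_i^2G+\alpha_iG+\beta G$, and Lemma~\ref{lem:poles} applies to $y$.

\item \emph{Projection.} This gadget is used only once we know that $T_g^{n_g}=\mathrm{id}$. Its input holds the solution $H$ of \eqref{eq:res} for some $y\in\cD$. Writing $y=\sum_\lambda y_\lambda$ in eigenvectors of $T_g$, we have $H=\sum_\lambda y_\lambda/q_\lambda$. Put $D'=D_g/q_1$. The unknown is $(w_0,w,t,G_0,G,G')$. We require that $(w_0,w)$ be parallel to the input, and that
\[
q_1G_0=D'(q_1w+t),\qquad \alpha_0(w_0,t,G,G')\parallel(w_0,\ t,\ G',\ G_0+G'+\beta G).
\]
We claim that $(w_0,t)$ holds $y_1$. Suppose that $G_0=\alpha_0^2G+\alpha_0G+\beta G$ were a polynomial in $z$ plus $D'e/q_1$, with $0\ne e\in\cD$. Its poles would be exactly $1/\rho$ and $1/\bar\rho$. Their ratio is not in $F$, so this contradicts Lemma~\ref{lem:poles}.

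If $w_0=0$ and $t\ne0$, scaling $t$ to $1$ gives this contradiction with $e=1$. If $w_0=t=0$, then $G_0=0$, and Lemma~\ref{lem:irred} makes the whole vector zero. So we may take $w_0=1$. Then $t$ is fixed by $\alpha_0$, so it lies in $\cD$. If $t\ne y_1$, we reach the same contradiction with $e=y_1+t$.
\end{enumerate}

{\bf The system.} Besides \eqref{eq:cocycle}, it has three parts.
\begin{itemize}
\item[(a)] For each $g\in\cG$, compute the resolvent $H$ of $y=1$, and apply both pole tests to $D_gH$.
\item[(b)] For all $g,g'\in\cG$, test that $T_gT_{g'}(1)+T_{g'}T_g(1)=0$.
\item[(c)] Run the program, with its tests, on the input $1$. Replace each $\Omega_l$ or $\Lambda_l$ by the corresponding twist. Replace each $E_l$ by a resolvent followed by a projection, with $g=\Lambda_l$.
\end{itemize}

{\bf Completeness.} Suppose the program accepts a small $U\ne0$. Then all values it computes are small. Set $(a_g,b_g)=(U,gU)$. In every gadget set $w_0=U$ and $w_g=gU$, and let a register that represents a value $Y$ be $(U,Y)$.

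In a resolvent gadget with input $Y$, take $H=\sum_\lambda Y_\lambda/q_\lambda$ and $H'=gH$, where $Y_\lambda$ is the sum of the monomials of $Y$ on which $g$ acts as $\lambda$. In a projection gadget take $t=Y_1$ and $G_0=D'(H+t/q_1)$. This $G_0$ is a polynomial in $z$, and so is the input $D_gH$ of each pole test.

The map $\alpha_i^2+\alpha_i+\beta$ multiplies $(z+i)^j$ by $\omega^{2j}+\omega^j+\beta\ne0$. Hence the required $G$ exists and is a polynomial of the same degree, and we take $G'=\alpha_iG$. All constraints now hold. Multiplying the resolvent and projection unknowns by the central element $D_g$ clears their denominators and gives a small solution.

{\bf Soundness.} Take a bounded solution. We first show that $a_g\ne0$ implies $c_g\ne0$ and $T_g^{n_g}=\mathrm{id}$. Let $H$ be the resolvent in part~(a).

If $c_g=0$, then $D_gH=D_g/(\beta z^2)$ has the single pole $0$. This contradicts the pole test at $1$. So $c_g\ne0$.

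The map $T_g^{n_g}$ is right multiplication by $e=T_g^{n_g}(1)\in\cD\setminus\{0\}$. Let $\chi$ be the minimal polynomial of $e$ over $Z$. It is irreducible and has degree at most $n^2$. By \eqref{eq:res}, every pole of $H$ has the form $\lambda/\rho'$, where $\rho'\in\{\rho,\bar\rho\}$ and $\lambda\ne0$ is an eigenvalue of $T_g$. For such a $\lambda$ we have $\chi(\lambda^{n_g})=0$.

Suppose that $D_gH$ has a pole. By the pole test at $0$, two poles have ratio $\omega^j$ with $1\le j\le2n^6$. Then $\chi$ has roots $\mu$ and $\kappa\mu$, where $\kappa\in F(\rho)$ has norm $\omega^{2jn_g}$ over $F$. Let $\gamma$ be a $Z$-automorphism of the algebraic closure with $\gamma(\mu)=\kappa\mu$. If $\gamma$ fixes $\rho$, then $\gamma^{|F|+1}$ multiplies $\mu$ by the norm of $\kappa$. Otherwise $\gamma^2$ does. In both cases $\omega^{2jn_gi}\mu$ is a root of $\chi$ for every $i$. This forces $|F|-1\le2jn_gn^2$, which is false.

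So $D_gH$ has no pole. But $H$ is nonzero and vanishes at $z=\infty$, so $H$ has a pole $\lambda/\rho'$, and this pole is a root of $D_g$. Therefore $\lambda^{n_g}$ equals $1$ or $(\rho/\bar\rho)^{\pm n_g}$. It follows that $e$ is algebraic over $F$. By Fact~\ref{fact:val}, $e\in F$, and so $e=\lambda^{n_g}$. This element of $F$ has norm one, so $e=1$.

Next, $a_g\ne0$ for every $g$. Otherwise \eqref{eq:cocycle} would give $a_{g^{-1}}\ne0$ and $c_{g^{-1}}=0$, which we have just excluded. So the analysis of every gadget applies. The $T_g$ commute by part~(b), since $T_gT_{g'}(y)=gg'(y)\,T_gT_{g'}(1)$.

We finish with the argument of Hilbert's Theorem~90. The maps $T_{\Omega_l}$ and $T_{\Lambda_l}$ on $\cD$ are $F$-linear, commute, and have orders dividing $|F^*|$. So they have a common eigenvector. Multiplying it on the left by $x_1^{e_1}\cdots x_d^{e_d}\tau^f$ multiplies these eigenvalues by $\zeta_l^{e_l}$ and $\zeta_l^f$, respectively. Since the $n_l$ are pairwise coprime, we can make all eigenvalues equal to $1$. Call the resulting vector $y_0$, and let $U=y_0^{-1}$. For $y\in\cD$ and $g\in\{\Omega_l,\Lambda_l\}$,
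\[
T_g(y)\,U=T_g\big((yU)\,y_0\big)\,U=g(yU).
\]
Thus right multiplication by $U$ turns the computation in part~(c) into the computation of the program on $U$. It preserves both kinds of test, so the program accepts $U$. \qed

\subsection{Proof of Lemma~\ref{lem:prog}}

Put $k_1=n_1n_2n_3$, $k_2=n_4n_5n_6$, $k_3=n_7$ and $k_4=n_8\cdots n_{15}$, so that $M=k_1k_2k_3k_4$. Let $\theta=\sigma^{-M/k_2}$ and $\Omega_0=\mathrm{id}$. We first encode $\varphi$ in difference equations over $K$. Their unknowns $y_s$ are indexed by $s\in[k_1]\times[k_2]\times[k_3]$, and we call the unknowns $y_{ij0}$ \emph{inputs}.

\begin{lemma}\label{lem:diff}
One can construct $k_4$ equations $\sum_{l=0}^d\sum_s\kappa_{a,l,s}\,\Omega_l(y_s)=0$, for $a\in[k_4]$, with small coefficients in $F[x_1,\dots,x_d]$, such that:
\begin{itemize}
\item[(i)] Every nonzero solution over $K$ has a nonzero input.
\item[(ii)] If some nonzero solution has inputs $y_{ij0}=\theta^j(a_i)b_j$ with $a_i,b_j\in K$, then $\varphi$ is satisfiable.
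\item[(iii)] If $\varphi$ is satisfiable, there is such a solution in which all $y_s$, $a_i$ and $b_j$ are small polynomials.
\end{itemize}
\end{lemma}

\begin{proof}
The first two steps are a standard arithmetization by routing, as in~\cite{PS94}.

{\bf Equations on a grid.} Let $\mathbb{G}=\langle\zeta_1\rangle\times\dots\times\langle\zeta_d\rangle$. By repeating literals and clauses, we may assume that $\varphi$ has exactly $\nu^2n$ clauses of three literals each. Index the occurrences of literals by $[3\nu^2]\times\mathbb{G}$, so that each clause has the form $\{3i,3i+1,3i+2\}\times\{\xi\}$. For each occurrence, let $t\in\{0,1\}$ be the value of its variable that satisfies the literal. Let $\pi$ be a permutation whose cycles are the sets of occurrences of the variables.

The formula is satisfiable exactly when some $F$-valued function $f$ on occurrences has $f\circ\pi=f$ and agrees with $t$ somewhere in every clause. View $f$ and $t$ as lists of functions $f_i,t_i$ on $\mathbb{G}$. With new functions $f_i'$, the condition on clauses becomes
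\[
f_i'=(f_{3i}+t_{3i})(f_{3i+1}+t_{3i+1}),\qquad f_i'\,(f_{3i+2}+t_{3i+2})=0 .
\]
A permutation of a product of $d+1$ sets is a composition of $2d+1$ permutations, each of which changes one coordinate only~\cite{Ben65}. Such a factorization is found by bipartite edge coloring. Factor $\pi$ in this way, and introduce a new list of functions for each stage. Each function at one stage is a linear combination of functions from the previous stage, possibly shifted along one axis of $\mathbb{G}$, with known functions as coefficients. Altogether we have $O(\nu^2)$ equations in $O(\nu^2)$ unknown functions.

{\bf Polynomial identities.} Call a polynomial in $F[x_1,\dots,x_d]$ \emph{reduced} if it has degree less than $n_l$ in each $x_l$. Represent every function by its reduced polynomial. Shifts along axis $l$ become powers of $\Omega_l$. Each equation then says that a polynomial of degree less than $2n_l$ in each $x_l$ vanishes on $\mathbb{G}$. This holds exactly when that polynomial equals
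\[
\sum_{\emptyset\ne I\subseteq\{1,\dots,d\}}\Big(1+\prod_{l\in I}x_l^{n_l}\Big)h_I
\]
for some reduced polynomials $h_I$, which we add as unknowns.

Expand every unknown in a basis of $F$ over $\F_2$. The unknowns are now reduced polynomials $c_1,\dots,c_k$ over $\F_2$, where $k=\nu^{2+o(1)}<\min(k_1,k_2)$. Put $c_0=1$ and $Q_{ij}=c_ic_j$. The identities are homogeneous linear equations, with small coefficients, in the $Q_{ij}$ and their shifts $\Omega_l^e(Q_{i0})$. Call these equations $(\dagger)$.

{\bf Difference equations.} Every $y\in K$ can be written uniquely as $\sum_e\gamma_ex^e$, where $\gamma_e\in K_0$ and $e\in[n_1]\times\dots\times[n_d]$. Define the $K_0$-linear map $\Dil(y)=\sum_e\gamma_ex^{2e}$. It is the composition, over $l=1,\dots,d$, of the maps
\[
y\mapsto\sum_{e,j\in[n_l]}x_l^e\,\zeta_l^{-je}\,\Omega_l^j(y).
\]
The $n_l$ are odd, so the monomials $x^{2e}$ are independent over $K_0$. Hence $y^2=\Dil(y)$ holds exactly when every $\gamma_e$ lies in $\F_2$, that is, when $y$ is a reduced polynomial over $\F_2$.

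We use the unknowns other than the inputs to record a straight-line computation. Each step applies one $\Omega_l$ or forms a linear combination, and each step has its defining equation. We compute
\[
Q_{ij}=\theta^{-j}(y_{ij0})\quad(0\le i,j\le k),
\]
then every $\Dil(Q_{i0})$ and every shift $\Omega_l^e(Q_{i0})$. A power of $\theta$ takes at most $\sum_ln_l$ steps. So $\nu^{5+o(1)}$ steps suffice, and there are enough unknowns. We require all unused unknowns to vanish, including the inputs with $\max(i,j)>k$. Finally we impose $(\dagger)$ and
\[
Q_{ij}=Q_{ji},\qquad \Omega_l(Q_{00})=Q_{00},\qquad Q_{ii}=\Dil(Q_{i0}).
\]
There are at most $\nu^{7+o(1)}\le k_4$ equations, and we pad them with trivial ones.

Property~(i) holds because the inputs determine all other unknowns linearly. For~(iii), take $a_i=c_i$ and $b_j=\theta^j(c_j)$, with $c_i=0$ for $i>k$.

For~(ii), the matrix $Q_{ij}=a_i\theta^{-j}(b_j)$ is nonzero, symmetric and of rank one. So $Q_{ij}=\lambda c_ic_j$ for some $\lambda\ne0$ and some nonzero vector $c$ over $K$. If $c_0=0$, then $Q_{ii}=\Dil(0)=0$ for all $i$, which is impossible. So we may take $c_0=1$. Then $\lambda=Q_{00}\in K_0$. All our equations are $K_0$-linear, so we may divide by $\lambda$. Now $c_i^2=\Dil(c_i)$, and hence the $c_i$ are reduced polynomials over $\F_2$ that satisfy $(\dagger)$. Thus $\varphi$ is satisfiable.
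\end{proof}

It remains to pack all unknowns into one element of $\cD$ and all equations into one test. For $s=(i,j,h)$ and $a\in[k_4]$, put
\[
e_s=iM/k_1+jM/k_2+hM/k_3,\qquad f_a=3M+aM/k_4,\qquad A_l=\sum_{a,s}\tau^{f_a-e_s}\,\sigma^{e_s}(\kappa_{a,l,s}).
\]
The $A_l$ are small. Let $\Lambda'=\Lambda_1\Lambda_2\Lambda_3$ and $\Lambda''=\Lambda_4\Lambda_5\Lambda_6$. On input $U$, the program computes $P=E_7U$ and makes three kinds of test:
\begin{align}
&\Lambda_lU+U=0\quad(8\le l\le15),\label{eq:support}\\
&E_1\cdots E_7\Big(\sum_{l=0}^dA_l\,\Omega_l(U)\Big)=0,\label{eq:linear}\\
&(P,\Lambda'P)\parallel(\Lambda''P,\Lambda''\Lambda'P).\label{eq:segre}
\end{align}
Modulo $M$, the $e_s$ are exactly the multiples of $k_4$. So \eqref{eq:support} says that $U=\sum_{s,t}\tau^{e_s+Mt}y_{s,t}$ with $y_{s,t}\in K$. In that case $P$ consists of the terms with $s=(i,j,0)$.

The $e_s$ are distinct modulo $k_1k_2k_3$, while the $f_a$ are multiples of $k_1k_2k_3$ that are distinct modulo $M$. Hence the left side of \eqref{eq:linear} equals
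\begin{equation}\label{eq:coeff}
\sum_{a,t}\tau^{f_a+Mt}\sum_{l,s}\sigma^{-Mt}(\kappa_{a,l,s})\,\Omega_l(y_{s,t}).
\end{equation}

{\bf Completeness.} Take the solution in Lemma~\ref{lem:diff}(iii), and let $U=\sum_s\tau^{e_s}y_s$. This element is small and nonzero, and it passes \eqref{eq:support} and \eqref{eq:linear}. Moreover $P=AB$, where $A=\sum_i\tau^{iM/k_1}a_i$ is fixed by $\Lambda''$ and $B=\sum_j\tau^{jM/k_2}b_j$ is fixed by $\Lambda'$. Both sides of \eqref{eq:segre} are therefore right multiples of $(A,\Lambda'A)$.

{\bf Soundness.} Suppose that $U\ne0$ is accepted, and let $t_0$ be the least $t$ for which some $y_{s,t}$ is nonzero. By \eqref{eq:coeff}, the elements $y_s=\sigma^{Mt_0}(y_{s,t_0})$ form a nonzero solution of the difference equations. By Lemma~\ref{lem:diff}(i), $P$ has a nonzero term with $t=t_0$.

By \eqref{eq:segre}, the element $\gamma=\Lambda'(P)P^{-1}$ is fixed by $\Lambda''$. Let $P'$ be a nonzero component of $P$ in an eigenspace of $\Lambda''$. Taking this component on both sides of $\Lambda'P=\gamma P$ gives $\Lambda'P'=\gamma P'$. So $P'^{-1}P$ is fixed by $\Lambda'$, and also by $\Lambda_7,\dots,\Lambda_{15}$.

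Write $P=P'\cdot(P'^{-1}P)$, and move a suitable power of $\tau^{M/k_2}$ from the first factor to the second. We obtain $P=AB$, where all exponents of $A$ are multiples of $M/k_1$ and all exponents of $B$ are multiples of $M/k_2$. Write
\[
A=\sum_{i\in[k_1],\,t}\tau^{iM/k_1+Mt}a_{i,t},\qquad B=\sum_{j\in[k_2],\,t}\tau^{jM/k_2+Mt}b_{j,t},
\]
and let $t_1$ and $t_2$ be the least values of $t$ that occur in $A$ and in $B$. Then $t_0=t_1+t_2$, and
\[
y_{(i,j,0),t_0}=\theta^j\big(\sigma^{-Mt_2}(a_{i,t_1})\big)\,b_{j,t_2}.
\]
Applying $\sigma^{Mt_0}$ preserves this form, so $\varphi$ is satisfiable by Lemma~\ref{lem:diff}(ii). \qed

\subsection{Proof of the Inapproximability Results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:sub} to $\varphi$, build the hypergraph, and let $k=(J+3C)2^u$. The hypergraph has size $N=2^{\Theta(L)}$ and is built in time $2^{O(L)}$. Each hyperedge has $O(n^2)$ vertices, which is at most $\log^2N$ for large $m$.

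If $\varphi$ is satisfiable, Lemma~\ref{lem:hyper} puts us in the first case of the theorem. Suppose it is not. Let $\eta=\delta_1L$, where the constant $\delta_1>0$ is so small that the bound $O(\eta)$ in Lemma~\ref{lem:hyper} is at most $\delta_0L$. Then every set of at most $2^{u+\eta}$ vertices contains fewer than $2^{-\eta}p$ hyperedges. For a small enough constant $c>0$ we have $(J+3C)N^c\le2^\eta$, so we are in the second case.

A polynomial-time algorithm that separates the two cases would decide 3SAT in time $2^{O(L)}=2^{m^{17/18+o(1)}}$. This contradicts Almost-ETH.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The claims for {\sc M$p$U} and {\sc Densest $k$-Subhypergraph} are immediate from Theorem~\ref{thm:main}. {\sc Small Set Bipartite Vertex Expansion} is {\sc M$p$U} stated on the incidence graph.

For bisection we use a reduction in the style of~\cite{RSS18}. Regard an {\sc M$p$U} instance as a list of $q$ sets. We may assume $q\ge2p$, by adding copies of the whole ground set. Create a vertex for each set, a special vertex $o$, and $q+1-2p$ isolated vertices. For each ground element, create a hyperedge consisting of $o$ and the sets that contain this element.

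In any bisection, the side without $o$ has $q+1-p$ vertices. It therefore includes at least $p$ sets, and the hyperedges that are cut correspond to the union of these sets. Conversely, any $p$ sets together with the isolated vertices form such a side. So the two optima are equal, and the size has grown only polynomially.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that Almost-ETH implies polynomial-ratio hardness for {\sc M$p$U}, and so for the hypergraph versions of dense subgraph and bisection problems. The question of~\cite{Man26} for graphs is still open. Our soundness proof uses the fact that a hyperedge counts only when \emph{all} of its vertices are chosen. In the incidence graph, a solution could satisfy one constraint of the subspace instance and still keep a constant fraction of the edges.

Hyperedges of constant size are a natural next step. Ours are larger only because they range over the groups $\Gamma_c$, which let Lemma~\ref{lem:fixed} enforce invariance with a constant loss. It would be enough to enforce this invariance with $O(1)$ linear maps.

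It would also be good to weaken the hypothesis. A subspace of $\F_2^{O(L)}$ holds only $O(L^2)$ bits, so an encoding like ours needs $L=\Omega(\sqrt m)$. Does polynomial hardness follow if one assumes only that 3SAT requires time $2^{m^\varepsilon}$ for some $\varepsilon>0$?

\end{document}
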